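# Multicast network coding needs alphabets of nearly linear size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every multicast network with $N$ receivers can be solved at capacity over any field with at least $N$ elements. The best known lower bound on the required alphabet size has been $\Omega(\sqrt N)$. We close this gap up to a polylogarithmic factor. There are networks with $N$ receivers on which every solution, linear or not, needs an alphabet of size $N/(\log N)^{O(1)}$. For linear codes in characteristic two, we show that the bound $N$ is exactly tight whenever $N$ is a power of two.

## 1. Introduction

A *multicast network* of rate $h$ is a finite acyclic directed graph with one source and a set of receivers, with $h$ edge-disjoint paths from the source to each receiver. Let $A$ be a finite alphabet with $|A|\ge2$. In a *code* over $A$, the source holds a message in $A^h$, and each edge carries one symbol, computed from the information at its tail. A code is a *solution* if every receiver can recover the message.

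A code is *scalar linear* if $A=\mathbb F_q$ and all edge functions are $\mathbb F_q$-linear. It is *vector linear* if $A=\mathbb F_p^d$ and all edge functions are $\mathbb F_p$-linear.

Let $q^*(N)$ be the maximum, over networks with at most $N$ receivers, of the least alphabet size that admits a solution. Logarithms are to base 2.

### Previous results

Li, Yeung and Cai [1] showed that linear solutions exist over large fields. Improving on Koetter and Médard [2], Jaggi et al. [3] showed that every field of size $q\ge N$ suffices. Thus $q^*(N)\le(1+o(1))N$.

Feder, Ron and Tavory [4] and Rasala Lehman and Lehman [5] gave networks that need size $\Omega(\sqrt N)$. Fragouli and Soljanin [6] proved that $\Theta(\sqrt N)$ is the correct order for $h=2$. Sun, Yin, Li and Long [7] gave further networks that need fields of size $\Omega(\sqrt N)$.

To my knowledge, no lower bound of larger order was known, even for scalar linear codes. Anderson et al. [8] write of the upper bound that "it is believed that this bound is not tight".

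### New results

**Theorem 1 (arbitrary codes).** For every integer $Q\ge2$ there is a multicast network with $O(Q\log^{25}Q)$ receivers that has no solution over any alphabet of size at most $Q$. Hence
$$\Omega\left(N/\log^{25}N\right)\le q^*(N)\le(1+o(1))N .$$

For linear codes we obtain smaller networks and better logarithmic factors.

**Theorem 2 (linear codes).** For every integer $Q\ge2$ there is a multicast network of rate $O(\log^3Q)$ with $O(Q\log^7Q)$ receivers that has no scalar linear solution over any field of size at most $Q$. With $O(Q\log^8Q)$ receivers one can exclude all vector linear solutions with $|A|\le Q$.

**Theorem 3 (characteristic two).** For every $N=2^k$, $k\ge1$, there is an explicit network with $N$ receivers that has no vector linear solution over $\mathbb F_2^d$ when $2^d<N$. In particular, it has no scalar linear solution over a field of characteristic two with fewer than $N$ elements.

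The proofs of Theorems 2 and 3 are elementary. Theorem 1 uses two published results on primitive permutation groups, stated in Section 4. Both depend on the classification of finite simple groups.

### Method

Our receivers are related to an idea of El Rouayheb and Soljanin [9]. They apply a coset code with parity-check matrix $H$ at the source. At full rate, secrecy against a wiretapper who sees independent coding vectors $C_W$ becomes the invertibility of
$$\begin{bmatrix}H\\ C_W\end{bmatrix}.$$
So a wiretapper imposes the same condition as a receiver who is given the syndrome. They use this to treat wiretappers like additional receivers in the algorithm of [3], which gives upper bounds on field size.

The correspondence can be read in the opposite direction. Each of our receivers can be viewed as such a wiretapper, with its own matrix $H$. The syndrome confines it to a coset, so it tests only a chosen part of the code. One receiver can also run the same test on arbitrarily many disjoint parts.

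Our main tests are cycles. A random short cycle defeats a fixed code with probability $\Omega(1/Q)$. There are few linear codes, so about $Q$ random cycles, up to logarithmic factors, defeat them all. Nonlinear codes are too numerous for this union bound. We show that a code escaping the short cycles must generate large alternating groups everywhere, and that about $Q$ very long cycles defeat all such codes.

## 2. Receivers as wiretappers

A *test system* consists of a set $V$ of *variables*, a set of *checks* $f$, each with a scope $\partial f\subseteq V$, and a list of *tests*. A test is a pair $(W,U)$, where $W$ is a set of checks, $U\subseteq V$, and there is a bijection $W\to U$ sending each check to a variable in its scope.

Functions $y_f:A^{\partial f}\to A$ *pass* the test $(W,U)$ if
$$x\longmapsto\big(x_{V\setminus U},\ (y_f(x))_{f\in W}\big)\quad\text{is injective on }A^V.\tag{1}$$
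For linear functions this is the condition of [9], with $H$ the projection onto $V\setminus U$.

**Lemma 4.** For each test system with $N$ tests there is a multicast network of rate $|V|$ with $N$ receivers, such that any solution over $A$ yields functions $y_f$ passing all tests. A scalar or vector linear solution yields functions that are linear in the same sense.

*Proof.* The source has one edge to a node $v$ for each $v\in V$. For each check $f$, add an edge $f\to f'$ and edges $v\to f$ for $v\in\partial f$. The receiver of $(W,U)$ has an edge from $f'$ for each $f\in W$, and from $v$ for each $v\notin U$. The bijection $W\to U$ gives $|V|$ edge-disjoint paths to this receiver.

In a solution, let $x\in A^V$ be the symbols leaving the source. The map from messages to $x$ is injective, hence bijective. The symbol on $f\to f'$ is a function $y_f$ of $x_{\partial f}$. The receiver's input is a function of $(x_{V\setminus U},(y_f)_{f\in W})$ and determines $x$. This proves (1). ∎

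We will use the following *restriction principle*. Suppose $(W',U')$ is a test with $W'\subseteq W$ and $U'\subseteq U$, and no check in $W\setminus W'$ involves a variable of $U'$. Then passing $(W,U)$ implies passing $(W',U')$. Indeed, two inputs that differ only on $U'$ agree on all checks of $W\setminus W'$.

**Proof of Theorem 3.** Take variables $0,1,\dots,k$, checks $f_i$ with scope $\{0,i\}$ for $1\le i\le k$, and a check $f_*$ with scope $\{1,\dots,k\}$. This is the pattern of a spike in matroid theory. Use the $2^k$ tests
$$(\{f_1,\dots,f_k\},\{1,\dots,k\}),\qquad(\{f_*\}\cup\{f_i:i\in S\},\ \{0\}\cup S)\quad(\emptyset\ne S\subseteq\{1,\dots,k\}).$$
For the test indexed by $S$, pick $j\in S$ and match $f_*$ to $j$, $f_j$ to $0$, and every other $f_i$ to $i$.

Suppose $\mathbb F_2$-linear functions on $A=\mathbb F_2^d$ pass all tests. Fix $a\ne0$ in $A$. By the first test, for each $i$ there is $u_i$ with $y_{f_i}(a,u_i)=0$. Write $y_{f_*}=\sum_iB_ix_i$.

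If $d<k$, then $\sum_{i\in S}B_iu_i=0$ for some nonempty $S$. Set $x_0=a$, $x_i=u_i$ for $i\in S$, and all other variables to $0$. The test indexed by $S$ cannot distinguish this input from $0$, a contradiction. ∎

## 3. Short cycles

From now on $Q$ exceeds a suitable absolute constant. This loses nothing, since a network that works for $Q$ works for all smaller values.

Let $k\ge2$ be the least integer with $2^k\ge(32k^3+1)Q$, and put $n=32k^3+1$. Then $k=O(\log Q)$ and $n=O(\log^3Q)$.

A *gain assignment* on a set $\Omega$ gives a permutation $\pi_{uv}$ of $\Omega$ to each ordered pair of distinct $u,v\in[n]$, with $\pi_{vu}=\pi_{uv}^{-1}$. A *short cycle* is a sequence $(v_0,\dots,v_{2k-1})$ of distinct elements of $[n]$. Its *holonomy* is
$$\pi_{v_{2k-1}v_0}\cdots\pi_{v_1v_2}\pi_{v_0v_1}.$$
Permutations are composed from right to left.

Labelings of simple cycles were used for field-size lower bounds in distributed storage by Kane, Lovett and Rao [10]. We need a quantitative statement for permutations. Its proof is Janzer's method for counting degenerate closed walks [11].

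**Lemma 5.** For any gain assignment on a set of size $m$, where $1\le m\le Q$, the holonomy of a uniformly random short cycle has a fixed point with probability at least $1/(2m)$.

*Proof.* Form the graph on $[n]\times\Omega$ joining $(u,x)$ to $(v,\pi_{uv}x)$. It is regular of degree $d=n-1=32k^3$. Let $w_j(z,z')$ count walks of length $j$ from $z$ to $z'$. The number of closed walks of length $2j$ is
$$W_{2j}=\sum_{z,z'}w_j(z,z')^2=\sum_\lambda\lambda^{2j},$$
where $\lambda$ runs over the $nm$ adjacency eigenvalues. Thus $W_{2k}\ge d^{2k}$. Hölder's inequality gives
$$W_{2k-2}\le(nm)^{1/k}W_{2k}^{1-1/k}\le2W_{2k}/d^2 .$$

Let $\mathcal P$ be the set of walks $z_0z_1\dots z_{k+1}$ in which $z_0$ has the same first coordinate as one of $z_1,\dots,z_k$. The number of closed $2k$-walks beginning with a member of $\mathcal P$ is $X=\sum_{\mathcal P}w_{k-1}(z_{k+1},z_0)$.

A vertex has at most one neighbour with any given first coordinate. So a walk $z_1\dots z_{k+1}$ extends to at most $k$ members of $\mathcal P$, and
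$$\sum_{\mathcal P}w_k(z_1,z_{k+1})\le kW_{2k}.$$
Grouping by $(z_0,z_1,z_{k+1})$ gives
$$\sum_{\mathcal P}\frac{w_{k-1}(z_{k+1},z_0)^2}{w_k(z_1,z_{k+1})}\le dW_{2k-2}.$$
By Cauchy–Schwarz, $X^2\le 2kW_{2k}^2/d$, so $X\le W_{2k}/(4k)$.

Every closed $2k$-walk with a repeated first coordinate is a rotation of a walk counted by $X$. Hence at least $W_{2k}-2kX\ge d^{2k}/2$ closed walks have distinct first coordinates. These correspond to pairs consisting of a short cycle and a fixed point of its holonomy. There are at most $d^{2k}$ short cycles, since $(d+1)(d-1)\le d^2$. Each has at most $m$ fixed points. ∎

**Corollary 6.** Let $\mathcal F$ be a finite nonempty family of gain assignments on nonempty sets of size at most $m\le Q$. There is a list of at most $2m\ln|\mathcal F|+1$ short cycles such that, for each member of $\mathcal F$, some listed holonomy has a fixed point.

*Proof.* A list of $t$ independent random short cycles fails with probability at most $|\mathcal F|e^{-t/(2m)}$. ∎

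**Proof of Theorem 2.** Take variables $[n]$ and one check for each edge $uv$ of $K_n$, with scope $\{u,v\}$. Include the $n(n-1)$ tests $(\{uv\},\{v\})$. They force $y_{uv}$ to be bijective in each argument. Define $\pi_{uv}$ by
$$x_v=\pi_{uv}(x_u)\iff y_{uv}(x_u,x_v)=y_{uv}(0,0).\tag{2}$$
This is a gain assignment on $A$, and every gain fixes $0$.

A short cycle defines a test consisting of its edges and its vertices. If its holonomy has a nonzero fixed point, this test fails. To see this, propagate the fixed point around the cycle by (2) and set all other variables to $0$. The test cannot distinguish the result from the zero input. This observation holds for nonlinear codes too.

For scalar linear codes the gains are multiplications by nonzero scalars. Over all fields of size at most $Q$ there are at most $Q^{n^2+1}$ such assignments. For vector linear codes the gains lie in $GL_d(\mathbb F_p)$, which has order at most $Q^{\log Q}$, so there are at most $Q^{n^2\log Q+1}$ assignments.

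Apply Corollary 6 to the restrictions of these assignments to $A\setminus\{0\}$, and add the resulting cycle tests. Since $n^2=O(\log^6Q)$, Lemma 4 gives the theorem. ∎

## 4. Permutation groups

We use the following two results.

**Fact A** (Maróti [12], sharpening Cameron). A primitive group $G$ of degree $a\ge2$ satisfies one of the following.

1. $(A_m)^b\le G\le S_m\wr S_b$, in the product action on $b$-tuples of $j$-subsets of $[m]$. Here $1\le j\le m/2$ and $a=\binom mj^b$.
2. $G$ is a Mathieu group of degree at most $24$.
3. $|G|\le a^{1+\log a}$.

In case 1 we have $jb\le\log a$, because $\binom mj\ge2^j$.

**Fact B** (Pyber and Shalev [13]). For an absolute constant $c$, the group $S_a$ has at most $a^{c\log a}$ conjugacy classes of primitive subgroups.

### 4.1 Tame assignments

Put $m_0=2\sqrt Q\log Q$. We may assume $24\le m_0\le Q$.

Consider a gain assignment on $A$, with $2\le|A|\le Q$, whose gains all fix $0$. Call it *tame* if some nonempty $\Omega\subseteq A\setminus\{0\}$ is invariant under all gains and satisfies one of these conditions:

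- (a) $|\Omega|\le m_0$;
- (b) the gains, restricted to $\Omega\cup\{0\}$, lie in a primitive group of order at most $Q^{1+\log Q}$.

**Lemma 7.** There is a list $\mathcal C$ of $O(Q\log^9Q)$ short cycles such that, for every tame assignment, some listed holonomy has a nonzero fixed point.

*Proof.* We count restrictions to $\Omega$ up to relabeling.

In case (a), the logarithm of their number is $O(n^2m_0\log Q)$. Corollary 6 gives $O(n^2m_0^2\log Q)=O(Q\log^9Q)$ cycles.

In case (b), choose the degree, the primitive group, the point $0$ and the gains. By Fact B, the logarithm of the number of choices is $O(n^2\log^2Q)$. Corollary 6 gives $O(Q\log^8Q)$ cycles. ∎

**Lemma 8.** Suppose an assignment is not tame. Let $B\ni0$ be an invariant set with $|B|\ge2$, and suppose the restricted gains lie in a primitive group $G$ on $B$. Then $|B|>m_0$ and $G\ge\operatorname{Alt}(B)$.

*Proof.* Taking $\Omega=B\setminus\{0\}$ shows that $|B|>m_0$ and $|G|>Q^{1+\log Q}$. So $G$ is in case 1 of Fact A.

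Suppose $(j,b)\ne(1,1)$. Then $m^2\le Q$ or $\binom m2\le Q$, so $m\le2\sqrt Q$. Let $\Omega$ consist of the tuples obtained from the point $0$ by exchanging one element in one of its $b$ subsets. This set is invariant under the stabilizer of $0$, and
$$1\le|\Omega|=bj(m-j)\le m_0 .$$
So the assignment is tame, a contradiction. Hence $j=b=1$. ∎

### 4.2 Generating the alternating group with few conjugates

A finite *loop* is a finite set $B$ with a product and a two-sided identity, denoted $0$, such that all translations $\lambda_z(x)=zx$ and $\rho_z(x)=xz$ are bijections. The translations generate the transitive group $\operatorname{Mlt}(B)$. A *subloop* is a subset containing $0$ and closed under the product.

Let $G\ge\operatorname{Mlt}(B)$ be a permutation group on $B$. We regard $G$-invariant partitions as equivalence relations, ordered by inclusion. The classes of such a partition have equal size, so a strict refinement at least halves the class size. Write $[\alpha]$ for the class of $0$ in $\alpha$. We need four standard facts.

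**(L1)** *$[\alpha]$ is a subloop, and the class of $x$ is $x[\alpha]$.* This holds because $\lambda_x$ permutes the classes and sends $0$ to $x$.

**(L2)** *The join of $\alpha$ and $\beta$ is their composition, and $[\alpha\vee\beta]=[\alpha][\beta]$.* Suppose $x\mathrel\alpha y\mathrel\beta z$. Write $z=yb$ with $b\in[\beta]$. Then $x\mathrel\beta xb\mathrel\alpha z$. So the two relations commute, and the claim follows from (L1).

**(L3)** *If $\alpha\wedge\beta$ is discrete, the product map $[\alpha]\times[\beta]\to[\alpha\vee\beta]$ is bijective. Moreover, every $g\in G$ fixing $0$ satisfies $g(xy)=g(x)g(y)$ for $x\in[\alpha]$, $y\in[\beta]$.* Both statements follow because $xy$ is the unique element that is $\beta$-equivalent to $x$ and $\alpha$-equivalent to $y$, and an $\alpha$-class meets a $\beta$-class in at most one point.

**(L4)** *A loop of size $a$ has at most $a^{\log a}$ automorphisms.* If $C$ is a subloop and $x\notin C$, then $xC$ is disjoint from $C$. So each new generator at least doubles a subloop, and at most $\log a$ elements generate the loop.

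**Lemma 9.** There is an integer $D=D(Q)=O(\log^4Q)$ with the following property. Let $B$ be a loop with $5\le|B|\le Q$, and let $\Lambda=\operatorname{Mlt}(B)$. Suppose $S\subseteq\operatorname{Sym}(B)$ and $\langle\Lambda,S\rangle\ge\operatorname{Alt}(B)$. Then some set of at most $D+1$ conjugates $u\Lambda u^{-1}$, each $u$ being a product of at most $D$ elements of $S$, generates a group containing $\operatorname{Alt}(B)$.

*Proof.* **Step 1: a group $\overline G\ge G$.** Let $G$ be transitive on $B$. If $G$ is primitive, put $\overline G=G$.

Otherwise, let $a$ be the least class size of a non-discrete $G$-invariant partition, and put $\ell(G)=\lfloor\log a\rfloor$. Let $\mathcal A(G)$ be the set of invariant partitions with class size in $[2^{\ell(G)},2^{\ell(G)+1})$. Each of these is a minimal non-discrete invariant partition and has more than one class. Let $\overline G$ be the group of all permutations preserving every member of $\mathcal A(G)$.

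In both cases, if $G$ does not contain $\operatorname{Alt}(B)$, neither does $\overline G$. Also,
$$\pi G\pi^{-1}\le\overline G\quad\Longrightarrow\quad\pi\text{ normalizes }\overline G.\tag{3}$$
This is clear for primitive $G$. For imprimitive $G$, the hypothesis gives $\mathcal A(G)\subseteq\mathcal A(\pi G\pi^{-1})=\pi\mathcal A(G)$. So $\pi$ permutes $\mathcal A(G)$, which proves (3).

**Step 2: a greedy chain.** Start with $u_0=1$, and write $G_i=\langle u_j\Lambda u_j^{-1}:j\le i\rangle$. Suppose $G_i$ does not contain $\operatorname{Alt}(B)$. We claim that there are $\pi\in S$ and $j\le i$ with
$$\pi u_j\Lambda u_j^{-1}\pi^{-1}\not\le\overline{G_i}.$$
If not, then by (3) both $S$ and $\Lambda$ normalize $\overline{G_i}$, and so does $\operatorname{Alt}(B)$. For $|B|\ge5$, a nontrivial subgroup of $\operatorname{Sym}(B)$ normalized by $\operatorname{Alt}(B)$ contains $\operatorname{Alt}(B)$. This contradicts Step 1.

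Put $u_{i+1}=\pi u_j$. Then $G_{i+1}\not\le\overline{G_i}$, and each $u_i$ is a product of at most $i$ elements of $S$. It remains to show that this chain has length $O(\log^4Q)$.

**Step 3: primitive members.** The integer $\lfloor\log|G_i|\rfloor$ strictly increases along the chain. Cases 2 and 3 of Fact A allow $O(\log^2Q)$ values of it.

In case 1 there are at most $\log^2Q$ pairs $(j,b)$, and each determines $m$. For each pair, the order lies between $(m!/2)^b$ and $(m!)^bb!$, which allows $O(\log^2Q)$ values. So the chain has $O(\log^4Q)$ primitive members.

**Step 4: redundant partitions.** Let $G\ge\Lambda$ be imprimitive. Call $\alpha\in\mathcal A(G)$ *redundant* if it lies below the join of the other members. Let $J(G)$ be the join of all members, and $J'(G)$ the join of the redundant ones. An empty join is discrete.

Put $X=[J'(G)]$, and let $G^X$ be the group induced on $X$ by its setwise stabilizer. We show that
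$$|G^X|\le Q^{1+\log Q}.\tag{4}$$
The argument is of a kind familiar from commutator theory [14].

Let $\alpha$ be redundant, and take a minimal set of other members whose join lies above $\alpha$. Let $\beta$ be one of them, and let $\gamma$ be the join of the rest. Then $\alpha\le\beta\vee\gamma$. Since $\alpha$ is minimal, both $\alpha\wedge\beta$ and $\alpha\wedge\gamma$ are discrete.

Let $g\in G$ fix $0$, and let $x,c\in[\alpha]$. By (L2) there is $y\in[\beta]$ with $y\mathrel\gamma c$. By (L3),
$$g(xc)\mathrel\gamma g(xy)=g(x)g(y)\mathrel\gamma g(x)g(c).$$
Both ends lie in $[\alpha]$, so they are equal. Thus $g$ restricts to an automorphism of the loop $[\alpha]$.

Now choose redundant $\alpha_1,\dots,\alpha_r$ with join $J'(G)$, none lying below the join of its predecessors. Each then has discrete meet with that join. By (L3) and induction, $|X|=\prod_i|[\alpha_i]|$, and $g|_X$ is determined by the restrictions $g|_{[\alpha_i]}$. By (L4) there are at most $|X|^{\log Q}$ possibilities for $g|_X$. The orbit–stabilizer theorem gives (4).

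**Step 5: imprimitive members.** These form an initial segment of the chain. Along it, $\ell(G_i)$ is nondecreasing and takes at most $\log Q$ values.

While $\ell$ is constant, the set $\mathcal A(G_i)$ strictly decreases, because $G_{i+1}\not\le\overline{G_i}$. Hence $J$ and $J'$ can only become finer, and each changes at most $\log Q$ times. So the segment splits into $O(\log^2Q)$ runs on which $\ell$, $J$ and $J'$ are all constant.

Consider consecutive groups $G_i,G_{i+1}$ in a run, and put $X=[J']$. Take $\alpha\in\mathcal A(G_i)\setminus\mathcal A(G_{i+1})$. Since $J$ is unchanged, $\alpha$ is redundant for $G_i$, so $[\alpha]\subseteq X$.

The set $[\alpha]$ is a block of $G_i$ but not of $G_{i+1}$, while $X$ is a block of both. Any element of $G_{i+1}$ that maps $[\alpha]$ to a set meeting $[\alpha]$ stabilizes $X$. It follows that $G_i^X$ is a proper subgroup of $G_{i+1}^X$. By (4), each run has length $O(\log^2Q)$. So there are $O(\log^4Q)$ imprimitive members. ∎

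## 5. The network for Theorem 1

### 5.1 Parameters

A *route* is a simple path from $1$ to $2$ in $K_n$ with at most three edges. A *type* is a pair $\tau=(p,e)$, where $p$ is a route and $e\in\{\mathsf l,\mathsf r\}$ is a *side*. Let $T$ be the set of types, and put
$$s=|T|\le2n^2,\qquad\delta=\frac1{32s(D+1)^3},\qquad R=Q!,\qquad t=\lceil6s\delta^{-1}Q\ln Q\rceil .$$
Then $t=O(Q\log^{25}Q)$. Fix an integer $M>R$ so large that
$$(M+1)^R\,2^{R(R+1)}\,(1-\delta)^{M-R}\le e^{-\delta M/2}.\tag{5}$$
The network will have $M$ stages. Its number of receivers will not depend on $M$.

### 5.2 A list of words

Let $A=\{0,\dots,q-1\}$ with $2\le q\le Q$. Call a group $\Gamma\le\operatorname{Sym}(A)$ *admissible* if there is $g\in\operatorname{Sym}(A)$ such that every element of $\Gamma g$ has at most one fixed point. Subgroups and conjugates of admissible groups are admissible.

**Lemma 10.** Let $\Gamma$ be transitive on $A$. Suppose $B\subseteq A$, $|B|>\sqrt q$, and all ordered pairs of distinct points of $B$ lie in one $\Gamma$-orbit. Then $\Gamma$ is not admissible.

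*Proof.* Fix $g$. The average of $|\gamma gB\cap B|$ over $\gamma\in\Gamma$ is $|B|^2/q>1$. So some $\gamma g$ maps two distinct points of $B$ into $B$. Some $\gamma'\in\Gamma$ maps their images back to them. Then $\gamma'\gamma g$ has two fixed points. ∎

A *scheme* consists of an alphabet size $q\in[2,Q]$ and permutations $g_{i,\tau},d_{i,\tau}\in\operatorname{Sym}(A)$ for $i\in[M]$ and $\tau\in T$.

A word $w\in T^M$ *survives* the scheme if there are admissible groups $\Gamma_0,\dots,\Gamma_M$ such that, for all but at most $R$ indices $i\in[M]$,
$$d_{i,w_i}\in\Gamma_{i-1}\quad\text{and}\quad\Gamma_i=g_{i,w_i}\Gamma_{i-1}g_{i,w_i}^{-1}.\tag{6}$$
The scheme is *restrictive* if the fraction of words that survive it is at most $e^{-\delta M/2}$.

**Lemma 11.** There is a list $\mathcal W$ of $t$ words such that no restrictive scheme is survived by every word of $\mathcal W$.

*Proof.* There are at most $Q\cdot Q^{2sMQ}$ schemes. For a fixed restrictive scheme, $t$ independent random words all survive with probability at most $e^{-\delta Mt/2}\le Q^{-3sMQ}$. The union bound is less than $1$. ∎

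### 5.3 The test system

Arrange stages $i=1,\dots,M$ cyclically. Stage $i$ has variables $(i,v)$ for $v\in[n]\cup\{\mathsf l,\mathsf r\}$. It has these checks:

- a check on $(i,u),(i,v)$ for each edge $uv$ of $K_n$;
- a ternary check on $(i,2),(i,\mathsf l),(i,\mathsf r)$;
- a check on $(i,e),(i+1,1)$ for each side $e$.

There are three kinds of tests.

**(T1)** For each check $f$ of stage 1 and each $v\in\partial f$, one test consists of the $M$ cyclic shifts of $f$ and the $M$ cyclic shifts of $v$.

**(T2)** For each short cycle in the list $\mathcal C$ of Lemma 7, one test consists of the checks and variables of its copies in all $M$ stages.

**(T3)** Each $w\in\mathcal W$ defines a long cycle. In stage $i$, where $w_i=(p,e)$, it follows $p$ from $(i,1)$ to $(i,2)$, crosses the ternary check to $(i,e)$, and continues to $(i+1,1)$. The test consists of the checks and variables on this cycle.

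In (T2) and (T3), each check is matched to the next variable on its cycle. The total number of tests is
$$O(n^2)+|\mathcal C|+t=O(Q\log^{25}Q).$$

## 6. Proof of Theorem 1

By Lemma 4, it suffices to show that no functions over $A=\{0,\dots,q-1\}$, with $2\le q\le Q$, pass all these tests. Suppose some do. We construct a restrictive scheme survived by every word of $\mathcal W$, contradicting Lemma 11.

### 6.1 Normalizing a stage

The $M$ shifts of any check have disjoint scopes. By (T1) and the restriction principle, every check function is bijective in each argument when the others are fixed.

Fix a stage and omit its index. Define gains $\pi_{uv}$ by (2). We may relabel the values of any variable by a permutation fixing $0$, since this preserves (1). Relabel the variables $2,\dots,n$ so that $\pi_{1u}=1$ for all $u$.

Let $\pi_p$ be the composition of the gains along a route $p$. The routes $p_0=(1,2)$, $(1,u,2)$ and $(1,u,v,2)$ give $1$, $\pi_{u2}$ and $\pi_{v2}\pi_{uv}$ respectively. So every gain lies in the group generated by the maps $\pi_p$.

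Let $y(x_2,x_{\mathsf l},x_{\mathsf r})$ be the ternary check function. Define a product on $A$ by
$$x_2=x_{\mathsf l}\,x_{\mathsf r}\iff y(x_2,x_{\mathsf l},x_{\mathsf r})=y(0,0,0).$$
All its translations are bijections, and $0\cdot0=0$. Relabel the variables $\mathsf l,\mathsf r$ so that $x\cdot0=x=0\cdot x$. This makes $A$ a loop. Put $\Delta=\operatorname{Mlt}(A)$.

For a side $e$, let $b_e$ be the permutation defined, as in (2), by the check from $e$ to variable $1$ of the next stage. For $z\in A$ put
$$\sigma_{(p,\mathsf l),z}=b_{\mathsf l}\,\rho_z^{-1}\pi_p,\qquad\sigma_{(p,\mathsf r),z}=b_{\mathsf r}\,\lambda_z^{-1}\pi_p .$$
Thus $\sigma_{\tau,z}$ propagates a value through the stage along type $\tau$, when the unused side variable equals $z$ and every traversed check has the value it takes on the zero input. Define
$$g_\tau=\sigma_{\tau,0},\qquad\Delta_\tau=\langle\sigma_{\tau,z}^{-1}g_\tau:z\in A\rangle .$$
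The groups $\Delta_{(p_0,\mathsf l)}$ and $\Delta_{(p_0,\mathsf r)}$ are generated by the right and left translations respectively. Hence
$$g_{(p,\mathsf l)}=g_{(p_0,\mathsf l)}\pi_p,\qquad\Delta=\langle\Delta_{(p_0,\mathsf l)},\Delta_{(p_0,\mathsf r)}\rangle.\tag{7}$$

Variable $1$ is never relabeled, so we can normalize all stages at once. We add a stage index $i$ to the notation when needed.

### 6.2 What the short cycles force

**Lemma 12.** In every stage, some set of at most $D+1$ groups $u\Delta u^{-1}$, each $u$ being a product of at most $D$ maps $\pi_p$, generates a group that is not admissible.

*Proof.* By (T2) and the restriction principle, no cycle in $\mathcal C$ has a holonomy with a nonzero fixed point. By Lemma 7, the gain assignment is not tame.

Choose a minimal subloop $B\ne\{0\}$ that is invariant under all $\pi_p$. One exists because $A$ is such a subloop. The group
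$$G=\langle\operatorname{Mlt}(B),\ \pi_p|_B:p\text{ a route}\rangle$$
is primitive. Indeed, the class of $0$ in a $G$-invariant partition is a subloop by (L1). It is invariant under every $\pi_p$, because $\pi_p$ fixes $0$. By minimality it is $\{0\}$ or $B$.

Lemma 8 gives $G\ge\operatorname{Alt}(B)$ and $|B|>m_0\ge\max(5,\sqrt q)$. Apply Lemma 9 with $S=\{\pi_p|_B\}$, and regard the resulting products $u$ as permutations of $A$.

Every translation of $B$ is the restriction of a translation of $A$ that preserves $B$. So the group generated by the $u\Delta u^{-1}$ contains elements inducing every even permutation of $B$. It is also transitive on $A$. By Lemma 10 it is not admissible. ∎

Let $\mathcal G$ be the set of admissible subgroups of $\operatorname{Sym}(A)$, so that $|\mathcal G|\le2^R$. On the Euclidean space $\mathbb R^{\mathcal G}$ define the following operators.

- $U(g)$ sends the basis vector of $\Gamma$ to that of $g\Gamma g^{-1}$. This is an orthogonal representation of $\operatorname{Sym}(A)$.
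- $E_\tau$ is diagonal, with entry $|\Gamma\cap\Delta_\tau|/|\Delta_\tau|$ at $\Gamma$. This entry is $1$ if $\Delta_\tau\le\Gamma$, and at most $1/2$ otherwise.
- For a group $G\le\operatorname{Sym}(A)$, $\Pi_G$ is the projection onto the coordinates $\Gamma$ with $G\not\le\Gamma$.

Put
$$K=\frac1s\sum_{\tau\in T}U(g_\tau)E_\tau .$$

**Lemma 13.** In every stage, the operator norm satisfies $\|K\|\le1-\delta$.

*Proof.* Suppose $\|\phi\|=1$ and $\|K\phi\|>1-\delta$. Put $v_\tau=U(g_\tau)E_\tau\phi$ and $\varepsilon=\sqrt{2s\delta}$. Since $K\phi$ is the mean of the $v_\tau$,
$$\sum_\tau\|v_\tau-K\phi\|^2+\sum_\tau\big(1-\|v_\tau\|^2\big)=s\big(1-\|K\phi\|^2\big)<\varepsilon^2 .$$
All terms on the left are nonnegative, so $\|v_\tau-K\phi\|<\varepsilon$. Since $(1-x)^2\le1-x^2$ on $[0,1]$, we also have
$$\|\phi-E_\tau\phi\|^2\le1-\|v_\tau\|^2<\varepsilon^2 .$$
Consequently $\|U(g_\tau)\phi-K\phi\|<2\varepsilon$ and $\|\Pi_{\Delta_\tau}\phi\|<2\varepsilon$ for every $\tau$. By (7),
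$$\|U(\pi_p)\phi-\phi\|<4\varepsilon\quad\text{for every route }p,\qquad\|\Pi_\Delta\phi\|<4\varepsilon .$$

Let $u$ be a product of at most $D$ maps $\pi_p$. Then $\|U(u)\phi-\phi\|\le4D\varepsilon$. Since $\Pi_{u\Delta u^{-1}}U(u)=U(u)\Pi_\Delta$, it follows that
$$\|\Pi_{u\Delta u^{-1}}\phi\|<4(D+1)\varepsilon .$$
Every admissible group fails to contain at least one of the conjugates in Lemma 12. Summing over those conjugates gives
$$1=\|\phi\|^2\le\sum_u\|\Pi_{u\Delta u^{-1}}\phi\|^2<16(D+1)^3\varepsilon^2=1,$$
a contradiction. ∎

**Lemma 14.** There are elements $d_{i,\tau}\in\Delta_{i,\tau}$ such that the scheme $(g_{i,\tau},d_{i,\tau})$ is restrictive.

*Proof.* Choose all $d_{i,\tau}\in\Delta_{i,\tau}$ and a word $w\in T^M$ uniformly and independently. For fixed groups $\Gamma_0,\dots,\Gamma_M$, the events (6) are independent over $i$. The probability of the $i$th event is the $(\Gamma_i,\Gamma_{i-1})$ entry of $K_i$.

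Take a union bound over the group sequences and over the exceptional set $I\subseteq[M]$. This gives
$$\Pr[w\text{ survives}]\le\sum_{|I|\le R}\mathbf 1^{\mathsf T}X_M^I\cdots X_1^I\,\mathbf 1,$$
where $X_i^I=K_i$ for $i\notin I$, and $X_i^I$ is the all-ones matrix for $i\in I$.

The all-ones matrix has norm $|\mathcal G|=\|\mathbf 1\|^2\le2^R$, and there are at most $(M+1)^R$ sets $I$. By Lemma 13 and (5), the sum is at most $e^{-\delta M/2}$. Some choice of the $d_{i,\tau}$ achieves at most this average. ∎

### 6.3 What the long cycles force

**Lemma 15.** For any choice of $d_{i,\tau}\in\Delta_{i,\tau}$, every $w\in\mathcal W$ survives the scheme $(g_{i,\tau},d_{i,\tau})$.

*Proof.* Fix $w\in\mathcal W$, and abbreviate $\sigma_{i,z}=\sigma_{i,w_i,z}$ and $g_i=g_{i,w_i}$. Define
$$P_0=\{1\},\qquad P_i=\{\sigma_{i,z_i}\cdots\sigma_{1,z_1}:z_1,\dots,z_i\in A\},$$
and let $\Gamma_i=\{\gamma\in\operatorname{Sym}(A):\gamma P_i=P_i\}$.

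*Every element of $P_M$ has at most one fixed point.* Set the unused side variable of stage $i$ to $z_i$, and all other variables off the long cycle to $0$. A fixed point of $\sigma_{M,z_M}\cdots\sigma_{1,z_1}$ extends to an input on which every check of the cycle has the same value as on the zero input. Two fixed points would give two inputs that violate (1) for the test (T3) of $w$.

*Each $\Gamma_i$ is admissible.* Pick $a\in P_i$ and put $c=g_M\cdots g_{i+1}$. For $\gamma\in\Gamma_i$ we have $c\gamma a\in P_M$. So its conjugate $\gamma ac$ has at most one fixed point.

*Condition (6) holds with at most $R$ exceptions.* We have $P_i=\bigcup_z\sigma_{i,z}P_{i-1}$. Thus $|P_i|$ is nondecreasing and at most $R$, so $|P_i|=|P_{i-1}|$ for all but at most $R$ indices. At an index with equality, $\sigma_{i,z}P_{i-1}=P_i$ for every $z$. In particular $P_i=g_iP_{i-1}$, which gives $\Gamma_i=g_i\Gamma_{i-1}g_i^{-1}$. Also $\sigma_{i,z}^{-1}g_i\in\Gamma_{i-1}$ for every $z$, which gives $d_{i,w_i}\in\Delta_{i,w_i}\le\Gamma_{i-1}$. ∎

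Lemmas 14 and 15 together contradict Lemma 11. So the network has no solution over any alphabet of size at most $Q$. Taking $Q=\lfloor cN/\log^{25}N\rfloor$, for a small absolute constant $c>0$ and large $N$, gives the lower bound on $q^*(N)$. The upper bound is that of [3]. This proves Theorem 1. ∎

## 7. Remaining questions

The worst-case alphabet size is $N^{1-o(1)}$ for scalar linear, vector linear and arbitrary codes. The logarithmic exponents above have not been optimized, and we do not determine whether $q^*(N)=\Theta(N)$. The networks in Theorems 1 and 2 are chosen at random, and the rate in Theorem 1 exceeds $Q!$. It remains to find explicit examples and to determine the alphabet size when the rate is a fixed constant $h\ge3$.
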